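\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\AAA}{\mathbb A}
\newcommand{\Fp}{\bar{\mathbb F}_p}
\newcommand{\HH}{\mathrm H}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\MM}{\mathcal M}
\newcommand{\VV}{\mathcal V}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\Hom}{\mathcal{H}om}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\depth}{\mathrm{depth}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}

\title{The Deligne--Simpson problem at $\ell=p$}
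\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which local monodromies occur for irreducible tame local systems on a punctured projective line in characteristic $p$ when the coefficients also have characteristic $p$. We show that the local data, and all their Frobenius twists, must be those of irreducible unitary complex local systems. We prove the converse for rigid data and every $p$, and for regular data of any rank when $p$ is large, for every position of the punctures. There are similar results for $p$-adic sheaves and for $\mathcal D$-modules in characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Ka}, N. Katz uses middle convolution to decide whether given rigid local data on the projective line come from an irreducible local system. The method depends on knowing how convolution changes local monodromy. At an irregular singularity of a $\mathcal D$-module in characteristic $0$ this was computed by D. Arinkin \cite{Ar1}, who also extended the algorithm to that setting \cite{Ar2}. At a wild singularity of an $\ell$-adic sheaf it was computed by A. Rojas-Le\'on \cite{RL}. Without the rigidity assumption, the existence question is the Deligne--Simpson problem. For complex matrices its answer is given by a root system whose reflections come from middle convolution \cite{CBS,CBH}.

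This work requires $\ell\neq p$ for sheaves, and characteristic $0$ for $\mathcal D$-modules. The excluded case is basic for the study of covers. Grothendieck's theory \cite[XIII]{SGA1} describes the Galois covers of order prime to $p$ of a punctured line in characteristic $p$, but it does not say which tame covers exist when $p$ divides the order of the group. For subgroups of $\GL_n(\Fp)$, the question of which branch data occur is the Deligne--Simpson problem at $\ell=p$.

We will show that this problem is governed by the compact group $\mathrm U(n)$. Write the eigenvalues of the local monodromies at $r$ points as a matrix $\theta$ with entries in $\frac1N\ZZ/\ZZ$. Suppose that the $n$ eigenvalues at each point are distinct, and that $p$ is large in terms of $n$, $r$ and $N$. We prove:

\begin{quote}
\emph{There is an irreducible tame representation into $\GL_n(\Fp)$ with local data $\theta$ if and only if each of $\theta,p\theta,p^2\theta,\dots$ is the local data of an irreducible unitary representation of the fundamental group of the $r$-punctured sphere.}
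\end{quote}

The unitary condition is decided by the linear inequalities of Agnihotri--Woodward and Belkale \cite{AW,Be}. It is necessary for all $\theta$ and all $p$, and for rigid $\theta$ it is sufficient for all $p$. It is not invariant under middle convolution, so Katz's algorithm does not carry over to this case.

The earlier results known to us concern special groups or special data. Raynaud \cite{Ra} gave a criterion for good reduction of three-point covers when $p$ divides the order of the group exactly once. Bouw and Wewers \cite{BW} treated three-point covers with group $\mathrm{PSL}_2(\FF_p)$, and Osserman \cite{Os} obtained existence criteria for certain covers of genus zero. For hypergeometric equations, conditions on the $p$-adic digits of the exponents appear in \cite{Ch,MP}.

We use the correspondence of Lange and Stuhler \cite{LS} between representations and Frobenius periodic bundles. Like Ducrohet--Mehta \cite{DM} and Esnault--Mehta \cite{EM}, we find periodic bundles by means of Hrushovski's theorem. For this one needs the Frobenius pull-back of a general parabolic bundle to be general, which is the main new step (proposition \ref{dominant}). We prove it by comparing two degrees. In a moduli space of connections of dimension $2d$, the Frobenius pull-backs form a projective variety of dimension $d$ whose degree grows at least like $p^d$. This variety is cut out by equations of degree $O(p)$. By B\'ezout's theorem it cannot lie in a subvariety of dimension less than $2d$ and bounded degree.

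\section{Local types and the unitary condition}

Fix integers $n\geq2$ and $r\geq3$, and put
$$
d=\frac{rn(n-1)}2-n^2+1.
$$
Then $d\geq1$ unless $(n,r)=(2,3)$, in which case $d=0$. A \emph{type} is an element of the compact torus
$$
\Theta=\Big\{\theta=(\theta_{ij})\in(\RR/\ZZ)^{r\times n}:\ \sum_{i,j}\theta_{ij}=0\Big\}.
$$
It is \emph{regular} if $\theta_{i1},\dots,\theta_{in}$ are distinct for every $i$. If $m_{i,a}$ is the multiplicity of $a$ in the $i$-th row, its index of rigidity is
$$
\rig(\theta)=(2-r)n^2+\sum_{i,a}m_{i,a}^2 .
$$
This equals $2-2d$ when $\theta$ is regular. A \emph{wall} is a set defined by an equation $\sum_i\sum_{j\in J_i}\theta_{ij}=0$ in $\RR/\ZZ$, where the sets $J_i$ have a common cardinality $m$ with $0<m<n$.

\begin{defn}
A type $\theta$ is \emph{unitary} if there are $A_1,\dots,A_r\in\mathrm U(n)$ acting irreducibly on $\CC^n$, with $A_1\cdots A_r=1$, such that $A_i$ has eigenvalues $\exp(2\pi\sqrt{-1}\,\theta_{ij})$. Let $\Omega\subset\Theta$ be the set of regular unitary types. The \emph{depth} of $\theta$ is its distance to $\Theta-\Omega$ in the sup norm.
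\end{defn}

These notions are invariant under $\theta\mapsto-\theta$ and under reordering the entries of a row. We will see that $\Omega$ is open, so it is the set of types of positive depth.

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\Fp$ be the algebraic closure of $\FF_p$ in $k$. Let $X=\PP^1_k$, let $D=\{x_1,\dots,x_r\}$ consist of distinct points, which we may take in $\AAA^1$, and put $U=X-D$. We write $z$ for the local coordinate $t-x_i$ at $x_i$. The $\Fp$-valued characters of the tame inertia group at $x_i$ are
$$
\chi_a(g)=g(z^a)/z^a,\qquad a\in\ZZ_{(p)}/\ZZ .
$$
A continuous representation $\rho:\pi_1^{\mathrm{tame}}(U)\to\GL_n(\Fp)$ has \emph{type} $\theta$ if its restriction to the inertia group at $x_i$ is $\bigoplus_j\chi_{\theta_{ij}}$ for every $i$. Every $\rho$ has a type, since the relation $\sum\theta_{ij}=0$ is forced by $\det\rho$.

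Our main result is the following.

\begin{thm}\label{main}
Let $\theta$ be a type with entries in $\ZZ_{(p)}/\ZZ$.
\begin{enumerate}
\item If there is an irreducible representation of type $\theta$, then $p^m\theta$ is unitary for every $m\geq0$.
\item If $\rig(\theta)=2$ and $p^m\theta$ is unitary for every $m\geq 0$, then there is an irreducible representation of type $\theta$, unique up to isomorphism.
\item Suppose that $d\geq1$. There is a constant $C\geq1$, depending only on $n$ and $r$, such that if
$$
\depth(p^m\theta)\geq Cp^{-1/d}\quad\text{for every }m\geq0,
$$
then there are infinitely many non-isomorphic irreducible representations of type $\theta$.
\end{enumerate}
\end{thm}

\begin{cor}\label{iff}
Suppose that $d\geq1$. Let $\theta$ be a regular type with $N\theta=0$, and let $p\geq(nrNC)^d$. There is an irreducible representation of type $\theta$ if and only if $p^m\theta$ is unitary for every $m\geq0$.
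\end{cor}

For example, if moreover $p\equiv1\pmod N$, then a regular type occurs over $\Fp$ exactly when it occurs in $\mathrm U(n)$. Part (3) of the theorem also applies to types whose order is much larger than $p$; see corollary \ref{density}. For hypergeometric types, the condition in part (2) is that the two sets of exponents interlace \cite{BH} after multiplication by every power of $p$.

Two cases are left open: types which are neither regular nor rigid, and regular non-rigid types for which some $p^m\theta$ has very small positive depth. We do not know whether the converse of (1) holds for them. We have also not computed $C$.

\section{Proof of the existence theorem}

We first translate the problem into one about parabolic bundles, which gives parts (1) and (2). The rest of the section is devoted to part (3).

A \emph{parabolic bundle} $E$ is a vector bundle on $U$ together with, at each $x_i$, a function $v$ on $E\otimes k((z))$ which in some basis has the form
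$$
v\Big(\sum_jf_je_j\Big)=\min_j\,(\ord f_j+\theta_{ij}),\qquad\theta_{ij}\in\RR .
$$
Such a basis is called \emph{adapted}. The $\theta_{ij}$ are its \emph{values}, and their classes modulo $\ZZ$ are the \emph{weights} of $E$. Morphisms are required not to decrease $v$. Adapted bases at all the $x_i$ span an extension $V$ of $E$ to $X$, and $\deg E=\deg V+\sum\theta_{ij}$ does not depend on their choice. Subbundles and quotients over $U$ inherit parabolic structures. A bundle \emph{of type $\theta$} is one with weights $\theta$ and degree $0$. It is \emph{stable} if all its proper non-zero subbundles have negative degree.

Choosing the values at each point in a half-open interval of length one, we recover the usual description by a bundle $V$ on $X$ with weighted flags at $D$. Families are defined in this way. The bundles of type $\theta$ form a smooth irreducible stack $\Bun_\theta(D)$, since it is a flag bundle over the stack of vector bundles of a given rank and degree. Stability is an open condition. The sheaf $\End(E)$ of parabolic endomorphisms on $X$ has Euler characteristic $\rig(\theta)/2$. For regular types, moving the values of adapted bases identifies the stacks $\Bun_\theta(D)$ for nearby $\theta$.

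Let $F$ be the absolute Frobenius of $X$. We make $F^*E$ a parabolic bundle by declaring the $F^*e_j$ to be adapted, with values $p\theta_{ij}$ (compare \cite{Wa}). This is well defined. Indeed, a matrix $(f_{jl})$ is a local endomorphism of $E$ if and only if
\begin{equation}\label{entries}
\ord f_{jl}\geq\theta_{il}-\theta_{ij}\quad\text{for all }j,l,
\end{equation}
and pull-back multiplies both sides by $p$. We have $\deg F^*E=p\deg E$. By Cartier descent on $U$, the subbundles of $F^*E$ which are horizontal for the canonical connection are the $F^*G$ with $G\subset E$. So $E$ is stable if and only if $F^*E$ is \emph{stable as a connection}, meaning that its proper non-zero horizontal subbundles have negative degree.

When the weights lie in $\frac1N\ZZ/\ZZ$ with $p\nmid N$, parabolic bundles are the same as vector bundles on the orbifold curve $\XX$ obtained from $X$ by taking $N$-th roots of $D$. This identification respects degrees and Frobenius pull-back.

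\begin{lem}\label{dictionary}
Let $N\theta=0$ with $p\nmid N$. Isomorphism classes of irreducible representations of type $\theta$ correspond bijectively to isomorphism classes of stable bundles $E$ of type $\theta$ such that $F^{s*}E\cong E$ for some $s\geq1$.
\end{lem}

\begin{proof}
This is the correspondence of \cite{LS}, applied to $\XX$. A representation $\rho$ of type $\theta$ factors through the Galois group of a finite \'etale cover $Y\to\XX$, and we may take $Y$ to be a smooth projective curve. Let $E_\rho$ be the sheaf of equivariant linear maps from $\rho$ to $\OO_Y$. It has type $\theta$, and it is periodic because $\rho$ is defined over a finite field.

A subbundle of the trivial bundle on $Y$ has degree $\leq0$, with equality only if it is constant. Hence $E_\rho$ is stable if and only if $\rho$ is irreducible. Taking global sections on $Y$ shows that $E_\rho$ determines $\rho$. Conversely, the fixed sections of an isomorphism $F^{s*}E\cong E$ form an $\FF_{p^s}$-local system $\mathbb L$ on $\XX$ with $\mathbb L\otimes\OO_\XX\cong E$. Its dual gives $\rho$.
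\end{proof}

Let $T$ be the scheme over $\ZZ$ of $r$-tuples of distinct points of $\AAA^1$.

\begin{lem}\label{stable}
There is a stable bundle of type $\theta$ on $(X,D)$ if and only if $\theta$ is unitary.
\end{lem}

\begin{proof}
Over $\CC$ this is the theorem of Mehta and Seshadri \cite{MS}; see \cite{Bi,Be} for genus zero. Let $\mathcal B\to T$ be the stack of bundles of type $\theta$. It is smooth with irreducible fibres, so it is irreducible. Since stability is open, $\theta$ is unitary if and only if the generic point of $\mathcal B$ is stable. This is the case as soon as some fibre contains a stable point.

Suppose that the fibre $\mathcal B_D$ contains no stable point. The bundle at its geometric generic point then has a proper non-zero subbundle of degree $\geq0$. Let $\mathcal P$ be the stack of pairs $G\subset E$, where $G$ has the rank, degree and weights of that subbundle. It is smooth over $T$, since obstructions lie in $\HH^2$ of a coherent sheaf on a curve. The map $\mathcal P_D\to\mathcal B_D$ is dominant, hence flat at some point. By the fibrewise criterion, $\mathcal P\to\mathcal B$ is flat at that point, so its image contains the generic point of $\mathcal B$. That point is therefore not stable, and $\theta$ is not unitary.
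\end{proof}

The degrees of the subbundles of $E$ lie in a finite union of cosets of $\ZZ$. So a stable bundle of regular type remains stable under a small change of weights, and $\Omega$ is open. The next proof adapts Katz's argument that cohomological rigidity implies rigidity \cite{Ka}.

\begin{prop}\label{rigid}
Let $N\theta=0$ with $p\nmid N$, and suppose that $\rig(\theta)=2$. If $E$ and $W$ are stable of types $\theta$ and $p\theta$, then $F^*E\cong W$.
\end{prop}

\begin{proof}
We work on $\XX$. The obstruction to a connection on $W$ is its Atiyah class in $\HH^1(\End(W)\otimes\omega_\XX)$. This space is dual to $\HH^0(\End(W))=k\cdot\mathrm{id}$, so the class vanishes if its trace does. The trace is the Atiyah class of $\det W$. It vanishes because $(\det W)^{\otimes N}$ is trivial and $p\nmid N$. So we can choose a connection on $W$.

The bundles $F^*E$ and $W$ have the same type. Hence the de Rham complex of $\Hom(F^*E,W)$ has Euler characteristic $\rig(p\theta)=2$, and its $\HH^0$ or its $\HH^2$ is non-zero. By Serre duality there is a non-zero horizontal map $F^*E\to W$ or $W\to F^*E$. Both are stable connections of degree $0$, so this map is an isomorphism.
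\end{proof}

From here through proposition \ref{dominant} we assume that $d\geq1$. Let $E$ have regular type $\theta$, and fix real representatives $\theta_{ij}$ of the weights. A \emph{connection} on $E$ is a connection $\nabla$ over $U$ such that $\nabla_{z\partial_z}$ does not decrease $v$. It acts on the line
$$
L_{ij}=\{v\geq\theta_{ij}\}/\{v>\theta_{ij}\}
$$
by a scalar $\xi_{ij}\in k$. We call $\xi=(\xi_{ij})$ its \emph{residue}.

Two connections with the same residue differ by a \emph{Higgs field}, that is, an $\OO_U$-linear map $\phi:E\to E\otimes\omega_U$ such that $\phi(z\partial_z)$ strictly increases $v$. If $\mathfrak g=\End(E)$, the trace pairing identifies Higgs fields with sections of $\mathfrak g^\vee\otimes\omega_X$. Since $\chi(\mathfrak g)=1-d$, they form a space of dimension
\begin{equation}\label{higgs}
h^1(\mathfrak g)=h^0(\mathfrak g)+d-1.
\end{equation}

We call $E$ \emph{good} if its endomorphisms are scalars and it has no non-zero nilpotent Higgs field. The estimates in the next proof follow Laumon \cite{La}; see also \cite{So} for parabolic bundles. We include them because we need them in characteristic $p$.

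\begin{lem}\label{bad}
For every regular $\theta$ and every $\xi$, the stack of pairs $(E,\nabla)$, with $E$ of type $\theta$ and not good and $\nabla$ of residue $\xi$, has dimension at most $2d-2$.
\end{lem}

\begin{proof}
Let $f$ be a nilpotent endomorphism or a nilpotent Higgs field on a parabolic bundle $E$ of any rank and degree, with distinct weights at each point. Filter $E$ by the kernels of the powers of $f$. Let $G_l$ be the graded pieces and $m_l$ their ranks. Let $\mathfrak p\subset\mathfrak g$ be the subsheaf preserving the filtration. Let $\mathfrak n$ be the sheaf of endomorphisms, respectively of Higgs fields, which lower it.

The deformations of $E$, together with its filtration and the section $f$ of $\mathfrak n$, are controlled by the complex
$$
[\,\cdot\,,f]:\mathfrak p\to\mathfrak n .
$$
At the generic point of $X$ the kernel is the centralizer of $f$. Its dimension is $\sum m_l^2=\mathrm{rank}\,\mathfrak p-\mathrm{rank}\,\mathfrak n$, so the map is generically surjective and the complex has no $\HH^2$. The automorphism group is the unit group of an algebra, hence smooth. So the stack of these triples has dimension at most $\chi(\mathfrak n)-\chi(\mathfrak p)$ at the given point.

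For Higgs fields we have $\mathfrak n=(\mathfrak g/\mathfrak p)^\vee\otimes\omega_X$, and the bound is $-\chi(\mathfrak g)$. Thus pairs $(E,\phi)$ with $E$ of type $\theta$ and $\phi$ nilpotent form a stack of dimension $\leq d-1$. Since $\phi$ can be scaled, the bundles admitting a non-zero nilpotent Higgs field form a locus of dimension $\leq d-2$. By \eqref{higgs}, those among them with $h^0(\mathfrak g)=1$ contribute at most $(d-2)+d$ to the dimension in the statement.

For endomorphisms we have $\mathfrak p/\mathfrak n=\bigoplus\End(G_l)$, and the bound is
$$
-\sum_l\chi(\End(G_l))=\sum_l\frac{(r-2)m_l^2-rm_l}2 .
$$
Now let $f$ be a non-scalar endomorphism of a bundle of type $\theta$. Its eigenvalues are constant; say there are $s$ of them. Apply the bound to the nilpotent part of $f$ on each generalized eigenbundle, and let $m_1,\dots,m_u$ be all the ranks which appear. Then $\sum m_l=n$ and $u\geq\max(s,2)$. Such pairs $(E,f)$ form a stack of dimension at most
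$$
s+\sum_l\frac{(r-2)m_l^2-rm_l}2=d+(s-1)-(r-2)\sum_{l<l'}m_lm_{l'} .
$$
We have $(r-2)\sum_{l<l'}m_lm_{l'}\geq u(u-1)/2\geq u-1\geq s-1$. Equality throughout would force $r=3$ and $n=u=2$, which is excluded. So the dimension is at most $d-1$.

It follows that the bundles with $h^0(\mathfrak g)=e\geq2$ form a locus of dimension $\leq d-1-e$. By \eqref{higgs} they contribute at most $(d-1-e)+(e+d-1)=2d-2$.
\end{proof}

Next we choose finitely many moduli spaces, independently of $p$. Consider the real matrices with
$$
0<\theta_{i1}<1,\qquad\theta_{i1}<\dots<\theta_{in}<\theta_{i1}+1,\qquad\sum\theta_{ij}\in\ZZ,
$$
whose class in $\Theta$ lies on no wall. This set has finitely many connected components, which we call \emph{chambers}. Their closures are rational convex polytopes. Up to reordering, every regular type has a representative in the closure of a chamber. For $\theta$ in a chamber $K$, no proper non-zero subbundle has degree $0$, and the stability of bundles and of connections depends only on $K$.

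Let $M_K\to T$ classify stable bundles with a trivialization of the line $L_{11}$. Let $\MM_K\to T\times\AAA^{rn}$ classify stable connections with such a trivialization, the second coordinate being the residue. These are algebraic spaces of finite type over $\ZZ$ with universal families. Indeed, stable objects have only scalar automorphisms, and stability is open and bounded. For the boundedness of connections, note that a gap greater than $r-2$ in the splitting type of $V$ gives a horizontal subbundle.

Over $\CC$, the space $M_K$ is smooth and projective over $T$, of relative dimension $d$ if it is not empty \cite{MS,Yo}, and $\MM_K$ is a quasi-projective scheme \cite[Theorem 2.1]{In}. We fix a finitely generated ring $R\subset\CC$ over which these properties hold for every $K$, and regard both spaces as $R$-schemes. If $p$ is large there is a homomorphism $R\to\Fp$, and we fix one. Since depths are at most $1/2$, the hypothesis of theorem \ref{main}(3) implies $p\geq(2C)^d$. So we may exclude finitely many primes by increasing $C$. Below, $c_1,c_2,\dots$ denote positive constants depending only on $n$ and $r$.

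For a family $\VV$ of flagged bundles over a base $S$, with projection $\pi:X\times S\to S$, define the real divisor class
$$
\lambda_\theta=-[\det\mathrm R\pi_*\VV(-1)]-\sum_{i,j}\theta_{ij}[L_{ij}].
$$
It does not change when $\VV$ is twisted by a line bundle from $S$, because the parabolic degree is $0$. By Grothendieck--Riemann--Roch, $[\det\mathrm R\pi_*\VV(-1)]=\pi_*\mathrm{ch}_2(\VV)$. For rational $\theta$, the class $\lambda_\theta$ is a positive multiple of the parabolic theta bundle. Over $\CC$ it descends to an ample class on the projective moduli space of semistable bundles of type $\theta$ \cite{Pa,Su}.

\begin{lem}\label{volume}
Let $\theta$ be a unitary type lying in a chamber $K$. On every geometric fibre of $M_K$ we have $\lambda_\theta^d\geq c_1\depth(\theta)^d$.
\end{lem}

\begin{proof}
The intersection number is constant in the family, so we work over $\CC$. Let $b\in\bar K$ be a rational point whose class is in $\Omega$. The natural morphism from the fibre of $M_K$ to the moduli space of semistable bundles of type $b$ is birational, because stable bundles of type $b$ exist. So $\lambda_b$ is nef and $\lambda_b^d>0$. Such points are dense in $\bar K$, hence $\lambda_b$ is nef for every $b\in\bar K$.

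Regularity and the stability condition are constant on the relative interior of each face of $\bar K$. As $\Omega$ is open, each face either has its relative interior in $\Omega$ or is disjoint from $\Omega$. Write $\theta=\sum t_lb_l$ as a convex combination of the barycentres $b_l$ of an increasing chain of at most $rn$ faces. The faces disjoint from $\Omega$ form an initial segment of the chain.

Let $\tau$ be the sum of the $t_l$ over the remaining faces. Then $\depth(\theta)\leq2\tau$. This is clear if $\tau=1$. Otherwise $\theta$ is within $2\tau$ of the largest face in the initial segment, since $\bar K$ has diameter at most $2$. So some $b_l$ in $\Omega$ has $t_l\geq\depth(\theta)/(2rn)$. Finally $\lambda_\theta=\sum t_l\lambda_{b_l}$ is a sum of nef classes, so $\lambda_\theta^d\geq t_l^d\lambda_{b_l}^d$. There are only finitely many barycentres, and the lemma follows.
\end{proof}

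Let $\varphi:X\to X$ be the $k$-morphism $t\mapsto t^p$, and put $D'=\varphi(D)$. If $\sigma$ is the Frobenius automorphism of $k$, then $F^*E=\varphi^*(E^\sigma)$, where $E^\sigma$ is a parabolic bundle on $(X,D')$. The description by adapted bases works in families, and gives a morphism of $k$-stacks
$$
\varphi^*:\Bun_{\eta}(D')\to\Bun_{p\eta}(D).
$$

Suppose that $\eta$ is unitary and lies in a chamber $K'$, and that $p\eta$ is represented, after reordering, by a point $\theta$ of a chamber $K$. We relabel the entries of $\eta$ so that
$$
a_{ij}=p\eta_{ij}-\theta_{ij}\in\ZZ .
$$
If $(e_j)$ is an adapted basis of $E'$ with values $\eta_{ij}$, then $(z^{-a_{ij}}\varphi^*e_j)$ is an adapted basis of $\varphi^*E'$ with values $\theta_{ij}$. The canonical connection therefore has residue $\xi_{ij}=-a_{ij}\bmod p$. Let $M'$ be the fibre of $M_{K'}$ over $D'$, and $\MM$ the fibre of $\MM_K$ over $(D,\xi)$. Pull-back with the canonical connection defines a morphism $\iota:M'\to\MM$.

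\begin{lem}\label{dormant}
The morphism $\iota$ is a closed immersion. Its image is the set of connections in $\MM$ with zero $p$-curvature, and $\iota^*\lambda_\theta=p\lambda_\eta$.
\end{lem}

\begin{proof}
Both spaces classify families up to twisting by line bundles from the base. A horizontal isomorphism between the pull-backs of two families descends over $X-D'$ by Cartier descent. It respects the parabolic structures by \eqref{entries}. So $\iota$ is a monomorphism. As $M'$ is proper and $\MM$ is separated, $\iota$ is a closed immersion.

Let $(E,\nabla)\in\MM(k)$ have zero $p$-curvature. Over $U$ it is the pull-back of a bundle $E'$. At $x_i$ the operator $\delta=\nabla_{z\partial_z}$ satisfies $\delta^p=\delta$, so the projectors onto its eigenspaces are polynomials in $\delta$. Take an adapted basis with values $\theta_{ij}$, and project its $j$-th vector to the $\xi_{ij}$-eigenspace. This changes the vector by one of larger value. We obtain an adapted basis $(f_j)$ with $\delta f_j=-a_{ij}f_j$. The vectors $z^{a_{ij}}f_j$ are horizontal, so they descend to a basis of $E'$ at $\varphi(x_i)$. Declare it adapted, with values $\eta_{ij}$. Then $\varphi^*E'=E$ as parabolic bundles, so $E'$ is stable of degree $0$. This identifies the image.

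Let $\VV'$ be the universal bundle on $X\times M'$, and $\VV$ the flagged bundle underlying its parabolic pull-back. The line bundles $L_{ij}$ of the two families are isomorphic. Near $x_i$, both $\VV$ and the ordinary pull-back $\varphi^*\VV'$ contain the lattice $\{v\geq b\}$ for large $b$. Filter the two quotients by $v$. In the first, $L_{ij}$ occurs once for each element of $\theta_{ij}+\ZZ_{\geq0}$ below $b$. In the second, it occurs once for each element of $p\eta_{ij}+\ZZ_{\geq0}$ below $b$. Since $\varphi$ has degree $p$, we get
$$
\pi_*\mathrm{ch}_2(\VV)=p\,\pi_*\mathrm{ch}_2(\VV')+\sum a_{ij}[L_{ij}].
$$
The formula for $\iota^*\lambda_\theta$ now follows from $a_{ij}+\theta_{ij}=p\eta_{ij}$.
\end{proof}

\begin{prop}\label{dominant}
There is a constant $C\geq 1$, depending only on $n$ and $r$, such that if $\depth(\eta)\geq Cp^{-1/d}$ and $p\eta$ is regular, then $\varphi^*:\Bun_\eta(D')\to\Bun_{p\eta}(D)$ is dominant.
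\end{prop}

\begin{proof}
A small change of $\eta$ alters neither the stacks nor the morphism. So we may assume that we are in the situation of lemma \ref{dormant}, with $\depth(\eta)\geq\frac12Cp^{-1/d}$. Put $Z=\iota(M')$, an irreducible projective variety of dimension $d$.

For each chamber $K$, fix once and for all an immersion of $\MM_K$ in a projective space over $R$, with hyperplane class $H$. Locally on $\MM_K$, the universal bundle is trivial on an open subset of the affine line which meets every fibre. After a Veronese embedding we may therefore assume the following. The scheme $\MM_K$ is covered by finitely many charts, each closed in the affine space complementary to a hyperplane. On each chart the universal connection is generically given by
$$
\nabla_{\partial_t}=\partial_t+P/h .
$$
Here $h$ and the entries of $P$ are polynomials in $t$ and in the affine coordinates, and $h$ is not identically zero on any fibre. These choices do not depend on $p$, $D$ or $\eta$.

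We first bound $\deg Z$ from below. The class $\lambda_\theta$ is a combination, with bounded coefficients, of finitely many fixed line bundles $L$ on $\MM_K$. For a fixed large $a$, all the bundles $aH\pm L$ are globally generated. Hence $\lambda_\theta^d\cdot Z\leq c_2\deg Z$. By lemmas \ref{dormant} and \ref{volume},
\begin{equation}\label{lower}
\deg Z\geq c_2^{-1}p^d\lambda_\eta^d\geq c_3\,C^dp^{d-1}.
\end{equation}

Let $B\subset\MM_K$ be the set of connections whose underlying parabolic bundle is not good. It is a constructible set which does not depend on $p$, $D$ or $\eta$. So the closures of the irreducible components of its geometric fibres over $T\times\AAA^{rn}$ have degree at most some $c_4$. By lemma \ref{bad}, the components of $B\cap\MM$ have dimension at most $2d-1$. The extra $1$ comes from the trivialization of $L_{11}$.

Suppose that the generic point of $Z$ lies in $B$, and work in a chart which meets $Z$. Then $Z$ is contained in an irreducible closed subvariety $Y\subset\MM$ with $\dim Y\leq2d-1$ and $\deg Y\leq c_4$. The $p$-curvature is $P_p/h^p$, where
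$$
P_1=P,\qquad P_{m+1}=h\,\partial_tP_m-m(\partial_th)P_m+PP_m .
$$
By lemma \ref{dormant}, $Z$ is the zero set in $Y$ of the coefficients of $P_p$ with respect to $t$. These have degree at most $c_5p$ in the affine coordinates, where we take $c_5\geq1$.

If $Y\neq Z$, intersect $Y$ with one of these equations which does not vanish on it, and replace $Y$ by a component containing $Z$. This lowers the dimension by one and, by B\'ezout's theorem, multiplies the degree by at most $c_5p$. We reach $Z$ after at most $d-1$ steps, so
$$
\deg Z\leq c_4(c_5p)^{d-1}.
$$
This contradicts \eqref{lower} if $C$ is large enough.

So $\varphi^*E'$ is good for $E'$ in a dense open subset $M^\circ\subset M'$. We claim that a good bundle $E$ carries only finitely many connections with residue $\xi$ and zero $p$-curvature. (A similar argument is used for opers in \cite{JP}.) The connections with residue $\xi$ form an affine space $\{\nabla_0+\phi\}$. The $p$-curvature is a polynomial function of $\phi$ of degree at most $p$, whose homogeneous part of degree $p$ is $\phi(\partial_t)^p$. This part vanishes only for nilpotent $\phi$, hence only for $\phi=0$. So the zero set has no points at infinity, and it is finite.

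The bundles with only scalar endomorphisms form an open substack of $\Bun_{p\eta}(D)$. It is a $\mathbb G_m$-gerbe over an irreducible algebraic space of dimension $d$. By the claim and the injectivity of $\iota$, the map from $M^\circ$ to this space has finite fibres. Since $\dim M^\circ=d$, it is dominant.
\end{proof}

We use Hrushovski's theorem in the following form \cite{Va}. Let $M$ be a geometrically irreducible variety over $\FF_q$, with Frobenius endomorphism $\mathrm{Fr}$. Let $\Phi:M^\circ\to M$ be a dominant morphism defined on a dense open subset. Then the points $x\in M^\circ(\Fp)$ such that $\Phi(x)=\mathrm{Fr}^s(x)$ for some $s\geq 1$ are Zariski dense.

\begin{proof}[{\bf Proof of theorem \ref{main}}]
(1) If $\rho$ is irreducible of type $\theta$, then raising its matrix entries to the power $p^m$ gives an irreducible representation of type $p^m\theta$. Now apply lemmas \ref{dictionary} and \ref{stable}.

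(2) By lemma \ref{stable} there is a stable bundle $E_m$ of type $p^m\theta$ for every $m$. It is unique, because the sheaf of morphisms between two such bundles has Euler characteristic $1$, and so has a non-zero section. Proposition \ref{rigid} gives $F^*E_m\cong E_{m+1}$. If $p^f\theta=\theta$, then $F^{f*}E_0\cong E_0$. We conclude by lemma \ref{dictionary}.

(3) Specialize $D$ to a set of $r$ distinct points defined over $\Fp$. The specialization map on tame fundamental groups is surjective, and it respects the inertia groups and their characters $\chi_a$ \cite[XIII]{SGA1}. So we may assume that $k=\Fp$.

Let $M$ be the moduli space of stable bundles of type $\theta$. By lemma \ref{stable} it is a non-empty open subset of a fibre of some $M_K$, hence an irreducible variety of dimension $d$. Choose $q=p^f$ such that $q\theta=\theta$, and such that $\FF_q$ contains $D$ and the image of $R$. Apply proposition \ref{dominant} to the types $\theta,p\theta,\dots,p^{f-1}\theta$ and to the Frobenius twists of $D$. It shows that pull-back by $t\mapsto t^q$ defines a dominant morphism $\Phi:M^\circ\to M$. Here $M^\circ\subset M$ is the open set of bundles with stable pull-back. Both $M^\circ$ and $\Phi$ are defined over $\FF_q$, and on $k$-points $F^{f*}=\Phi\circ\mathrm{Fr}$.

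Let $x\in M^\circ(k)$ satisfy $\Phi(x)=\mathrm{Fr}^s(x)$. Its orbit under $\mathrm{Fr}$ is finite and contained in $M^\circ$, and $F^{f*}$ acts on this orbit as the permutation $\mathrm{Fr}^{s+1}$. So the bundle $x$ is periodic. Such points are dense in $M$, and $d\geq1$, so there are infinitely many of them. We conclude by lemma \ref{dictionary}.
\end{proof}

\begin{proof}[{\bf Proof of corollary \ref{iff}}]
We have $p>N$, so every $p^m\theta$ is regular and killed by $N$. By theorem \ref{main}, it is enough to show that a regular unitary type killed by $N$ has depth at least $1/(nrN)$. In a stable bundle of such a type, every proper non-zero subbundle has degree $\leq-1/N$. Moreover, the weights at each point are at least $1/N$ apart. If each weight moves by less than $1/(nrN)$, the type remains regular and the bundle remains stable. By lemma \ref{stable} the new type is in $\Omega$.
\end{proof}

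\section{Consequences and variants}

Theorem \ref{main} determines, for large $p$, the proportion of types with eigenvalues in $\FF_{p^f}$ which occur. Let $\nu$ be the measure of $\Omega$ for the Haar probability measure on $\Theta$. For $(n,r)=(2,3)$, the spherical triangle inequalities give $\nu=1/3$.

\begin{cor}\label{density}
Fix $f\geq1$. Among the types killed by $p^f-1$, the proportion of those which come from an irreducible representation tends to $\nu^f$ as $p\to\infty$, uniformly in $D$.
\end{cor}

\begin{proof}
The tuples $(\theta,p\theta,\dots,p^{f-1}\theta)$ form a finite subgroup of $\Theta^f$. A character $(u_0,\dots,u_{f-1})$ of $\Theta^f$ is trivial on it only if $\sum p^mu_m$ is divisible by $p^f-1$. For a fixed non-trivial character this fails when $p$ is large. So these subgroups become equidistributed.

The boundary of $\Omega$ is contained in the union of the walls and of the non-regular types, which is a closed set of measure zero. Theorem \ref{main}(1) therefore bounds the upper limit by $\nu^f$. By part (3), or by part (2) if $d=0$, the lower limit is at least the $f$-th power of the measure of $\{\depth>\epsilon\}$, for every $\epsilon>0$. Now let $\epsilon\to0$.
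\end{proof}

We turn to $p$-adic coefficients. A tame lisse $\bar\QQ_p$-sheaf on $U$ has \emph{type} $\theta$ if its local monodromies are the sums of the Teichm\"uller lifts of the $\chi_{\theta_{ij}}$.

\begin{cor}
Let $\theta$ be a type with entries in $\ZZ_{(p)}/\ZZ$ which lies on no wall. Assume that $\rig(\theta)=2$, or that the hypotheses of corollary \ref{iff} hold. There is a tame lisse $\bar\QQ_p$-sheaf of type $\theta$ on $U$ if and only if $p^m\theta$ is unitary for every $m\geq0$.
\end{cor}

\begin{proof}
The reduction of such a sheaf is a representation of type $\theta$. It is irreducible, since the determinant of a proper non-zero subrepresentation would put $\theta$ on a wall. So it is enough to show that every representation $\rho:\pi_1(\XX)\to\GL_n(\FF_q)$ lifts to the Witt vectors of $\FF_q$.

The successive obstructions lie in $\HH^2(\pi_1(\XX),\mathrm{ad}\,\rho)$, which injects into $\HH^2(\XX,\mathrm{ad}\,\rho)$. By the Artin--Schreier sequence, the latter is the cokernel of $F-1$ on the finite-dimensional $k$-vector space $\HH^1(\XX,\mathrm{ad}\,\rho\otimes_{\FF_p}\OO_\XX)$. This cokernel is zero because $k$ is algebraically closed.
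\end{proof}

Our last variant concerns $\mathcal D$-modules. A \emph{stratified bundle} on $U$ is a vector bundle with an action of the full ring of differential operators. Equivalently, it is a sequence of bundles $E_m$ on $U$, for $m\geq0$, with isomorphisms $F^*E_{m+1}\cong E_m$ \cite{Gi}.

It is \emph{regular singular} if at each $x_i$ it has a lattice $V$ which is stable under the operators $\delta_s=z^s\partial_z^{(s)}$, where $\partial_z^{(s)}$ is the divided derivative. These operators act on $V/zV$ with joint eigenvalues $\binom{\alpha_{ij}}s$, for some $\alpha_{ij}\in\ZZ_p$. The classes of the $\alpha_{ij}$ in $\ZZ_p/\ZZ$ are the \emph{exponents}. They do not depend on $V$, and $E_0\otimes k((z))$ has a basis with $\delta_se_j=\binom{\alpha_{ij}}se_j$; see \cite[Section 3]{Gi} and \cite{Ki}. Multiplying the $e_j$ by powers of $z$, we can obtain any representatives of the exponents. The sum of all the exponents is zero in $\ZZ_p/\ZZ$.

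\begin{thm}\label{stratified}
Let $\alpha\in\ZZ_p^{r\times n}$ satisfy $\sum\alpha_{ij}=0$. Let $\theta_m\in\Theta$ be the image of $\alpha/p^m$ under $\QQ_p/\ZZ_p\subset\RR/\ZZ$.
\begin{enumerate}
\item If there is an irreducible regular singular stratified bundle with exponents $\alpha$, then $\theta_m$ is unitary for all large $m$.
\item Suppose that $d\geq1$ and that $k$ is uncountable. If $\depth(\theta_m)\geq Cp^{-1/d}$ for all large $m$, then such a stratified bundle exists.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Take bases $(e_j)$ as above, and integers $A_{ij}\equiv\alpha_{ij}\pmod{p^m}$. The vectors $z^{-A_{ij}}e_j$ are killed by $\delta_s$ for $0<s<p^m$, so they descend to a basis of $E_m$ at $x_i$. Declare it adapted, with values $-A_{ij}/p^m$. Then $F^*E_{m+1}\cong E_m$ as parabolic bundles. The integer $\deg E_0=p^m\deg E_m$ is congruent to $-\sum A_{ij}$, hence to $0$, modulo $p^m$. As this holds for every $m$, all the degrees vanish, and $E_m$ has type $-\theta_m$.

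By lemma \ref{stable} it is enough to show that $E_m$ is stable for large $m$ (compare \cite{EM}). The proper non-zero subbundles of $E_0$ of degree $\geq0$ are parametrized by a scheme $Q$ of finite type over $k$. Those preserved by the differential operators of order $<p^m$ form a decreasing sequence of closed subsets $Q_m\subset Q$. By irreducibility, no $k$-point lies in all of them. Since $Q$ is noetherian, $Q_m$ is empty for large $m$. If $E_m$ were not stable, the pull-back of a destabilizing subbundle would give a point of $Q_m$.

(2) Put $\epsilon=Cp^{-1/d}$, and suppose that $\depth(\theta_m)\geq\epsilon$ for $m\geq m_0$. Let $k_0\subset k$ be a countable algebraically closed field containing $D$. Let $M_m$ be the moduli space over $k_0$ of stable bundles of type $-\theta_m$. Choose $E_{m_0}\in M_{m_0}(k)$ generic over $k_0$.

By proposition \ref{dominant}, $\varphi^*$ is a dominant rational map $M_{m+1}^\sigma\dashrightarrow M_m$ between $k_0$-varieties of the same dimension. So every generic $k$-point of the target has a preimage, which is again generic. By induction we obtain generic bundles $E_m$, for $m\geq m_0$, with $F^*E_{m+1}\cong E_m$. Define the remaining $E_m$ by pull-back. This gives a stratified bundle.

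The weights of $E_0$ are zero. Let $V=\{v\geq0\}$ be its lattice at $x_i$. For every $m$, an adapted basis $(f_j)$ of $E_m$ gives a basis $(z^{A_{ij}}F^{m*}f_j)$ of $V$, with $A_{ij}\equiv\alpha_{ij}\pmod{p^m}$. For $s<p^m$, the operator $\delta_s$ acts on this basis by $\binom{A_{ij}}s=\binom{\alpha_{ij}}s$. Hence the stratified bundle is regular singular with exponents $\alpha$.

It remains to prove irreducibility. Let $m\geq m_0$, and let $G\subset E_m$ be a proper non-zero subbundle. At $x_1$, raise by $\epsilon/2$ a weight which occurs in $G$, and lower by $\epsilon/2$ a weight which does not. The type stays in $\Omega$ during this motion, so the generic bundle $E_m$ is also stable for the new weights. It follows that $\deg G<-\epsilon/2$.

A proper non-zero stratified subbundle $(G_m)$ would therefore satisfy
$$
\deg G_0=p^m\deg G_m<-p^m\epsilon/2
$$
for all $m\geq m_0$, which is impossible.
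\end{proof}

\begin{thebibliography}{SGA1}

\bibitem[AW]{AW} S. Agnihotri and C. Woodward, \emph{Eigenvalues of products of unitary matrices and quantum Schubert calculus}, Math. Res. Lett. 5 (1998).

\bibitem[Ar1]{Ar1} D. Arinkin, \emph{Fourier transform and middle convolution for irregular $\mathcal D$-modules}, preprint (2008).

\bibitem[Ar2]{Ar2} D. Arinkin, \emph{Rigid irregular connections on $\PP^1$}, Compos. Math. 146 (2010).

\bibitem[Be]{Be} P. Belkale, \emph{Local systems on $\PP^1-S$ for $S$ a finite set}, Compos. Math. 129 (2001).

\bibitem[BH]{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem[Bi]{Bi} O. Biquard, \emph{Fibr\'es paraboliques stables et connexions singuli\`eres plates}, Bull. Soc. Math. France 119 (1991).

\bibitem[BW]{BW} I. Bouw and S. Wewers, \emph{Stable reduction of modular curves}, in Modular curves and abelian varieties, Progr. Math. 224, Birkh\"auser, 2004.

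\bibitem[Ch]{Ch} G. Christol, \emph{Fonctions hyperg\'eom\'etriques born\'ees}, Groupe d'\'etude d'analyse ultram\'etrique 14 (1986--87).

\bibitem[CBH]{CBH} W. Crawley-Boevey and A. Hubery, \emph{The Deligne--Simpson problem}, preprint (2025).

\bibitem[CBS]{CBS} W. Crawley-Boevey and P. Shaw, \emph{Multiplicative preprojective algebras, middle convolution and the Deligne--Simpson problem}, Adv. Math. 201 (2006).

\bibitem[DM]{DM} L. Ducrohet and V. B. Mehta, \emph{Density of vector bundles periodic under the action of Frobenius}, Bull. Sci. Math. 134 (2010).

\bibitem[EM]{EM} H. Esnault and V. B. Mehta, \emph{Simply connected projective manifolds in characteristic $p>0$ have no nontrivial stratified bundles}, Invent. Math. 181 (2010).

\bibitem[Gi]{Gi} D. Gieseker, \emph{Flat vector bundles and the fundamental group in non-zero characteristics}, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975).

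\bibitem[In]{In} M. Inaba, \emph{Moduli of parabolic connections on curves and the Riemann--Hilbert correspondence}, J. Algebraic Geom. 22 (2013).

\bibitem[JP]{JP} K. Joshi and C. Pauly, \emph{Hitchin--Mochizuki morphism, opers and Frobenius-destabilized vector bundles over curves}, Adv. Math. 274 (2015).

\bibitem[Ka]{Ka} N. M. Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139, Princeton University Press, 1996.

\bibitem[Ki]{Ki} L. Kindler, \emph{Regular singular stratified bundles and tame ramification}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[LS]{LS} H. Lange and U. Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. 156 (1977).

\bibitem[La]{La} G. Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. 57 (1988).

\bibitem[MP]{MP} B. H. Matzat and M. van der Put, \emph{Iterative differential equations and the Abhyankar conjecture}, J. Reine Angew. Math. 557 (2003).

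\bibitem[MS]{MS} V. B. Mehta and C. S. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980).

\bibitem[Os]{Os} B. Osserman, \emph{Linear series and the existence of branched covers}, Compos. Math. 144 (2008).

\bibitem[Pa]{Pa} C. Pauly, \emph{Espaces de modules de fibr\'es paraboliques et blocs conformes}, Duke Math. J. 84 (1996).

\bibitem[Ra]{Ra} M. Raynaud, \emph{Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$}, Ann. Sci. \'Ecole Norm. Sup. (4) 32 (1999).

\bibitem[RL]{RL} A. Rojas-Le\'on, \emph{Katz--Radon transform of $\ell$-adic representations}, arXiv preprint (2011).

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[So]{So} A. Soibelman, \emph{The very good property for parabolic vector bundles over curves}, Lett. Math. Phys. 108 (2018).

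\bibitem[Su]{Su} X. Sun, \emph{Degeneration of moduli spaces and generalized theta functions}, J. Algebraic Geom. 9 (2000).

\bibitem[Va]{Va} Y. Varshavsky, \emph{Intersection of a correspondence with a graph of Frobenius}, J. Algebraic Geom. 27 (2018).

\bibitem[Wa]{Wa} Y. Wakabayashi, \emph{Frobenius pull-back of parabolic bundles and dormant opers}, preprint (2024).

\bibitem[Yo]{Yo} K. Yokogawa, \emph{Compactification of moduli of parabolic sheaves and moduli of parabolic Higgs sheaves}, J. Math. Kyoto Univ. 33 (1993).

\end{thebibliography}

\end{document}
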